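\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\e}{\varepsilon}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

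\begin{document}

\title[Invertibility of heavy-tailed random matrices]
{Invertibility of heavy-tailed random matrices: the critical moment is $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an $n\times n$ matrix with i.i.d.\ non-constant real entries.
We prove that if the entries have a finite moment of some order $\alpha>2/3$,
then the smallest singular value of $A$ is below $\e n^{-1/2}$ with probability
at most $C\e+2e^{-cn}$. Rudelson and Vershynin proved this estimate for
subgaussian entries, and it was known under a finite second moment.
The exponent $2/3$ cannot be lowered. Under a finite moment of order
$\alpha\le 2/3$, we show that the smallest singular value is at least
$n^{1-1/\alpha-o(1)}$ with high probability, and that this exponent is optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Invertibility under weak moment assumptions}

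This paper finds the critical moment for the basic invertibility estimate
for square random matrices.

Let $A$ be an $n\times n$ matrix whose entries are independent copies of a real
random variable $\xi$, and let $s_n(A)=\min_{\|x\|=1}\|Ax\|$ be its smallest
singular value. For Gaussian entries, $s_n(A)$ is of order $n^{-1/2}$ \cite{Ed}.
Rudelson and Vershynin \cite{RV} proved that for every centered subgaussian $\xi$
of unit variance,
\begin{equation}\label{RV}
  \P\big(s_n(A)\le \e n^{-1/2}\big)\le C\e+2e^{-cn}\qquad\text{for all }\e\ge0.
\end{equation}

This theorem has been improved in two directions. The first concerns the
constants. Sah, Sahasrabudhe and Sawhney \cite{SSS} obtained $C=1+o(1)$ for
subgaussian entries. For random signs, Tikhomirov \cite{T-Ber} found the optimal
exponential rate, He and Cheng \cite{HC} proved the conjecture of Spielman and
Teng that one can take $C=1$, and Gong \cite{Go} obtained both at once.
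The exact asymptotics of the singularity probability are due to Hu, Song and Wu
\cite{HSW}.

The second direction, which we pursue here, concerns the hypotheses. Rebrova and
Tikhomirov \cite{RT} proved \eqref{RV} for all centered $\xi$ of unit variance.
After work of Livshyts \cite{Li}, the estimate was extended by Livshyts,
Tikhomirov and Vershynin \cite{LTV} to independent, uniformly anti-concentrated
entries with $\E\|A\|_{\HS}^2=O(n^2)$. For a fixed law $\xi$, this condition again
means that the variance is finite.

Less is known beyond the second moment. There are results for entries with
bounded densities \cite{T-dens} and for stable entries \cite{Lo}. For
sufficiently tall matrices, the optimal lower bound needs no moments at all
\cite{T-tall}, and one might hope for the same in \eqref{RV}. On the other hand,
Livshyts \cite{Li}, who discusses some examples with infinite variance, remarks
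that it is unclear what to expect even when $\E|\xi|<\infty$ and $\E\xi^2=\infty$.

We show that \eqref{RV} survives the loss of the variance, and even of the mean,
but that it does require a moment assumption.

\begin{theorem}[Invertibility above the critical moment]\label{t:main}
Let $\xi$ be non-constant, and suppose that $\E|\xi|^\alpha<\infty$ for some
$\alpha>2/3$. Then \eqref{RV} holds for all $n$, with $C,c>0$ depending only on
the law of $\xi$.
\end{theorem}

For smaller $\alpha$, the scale $n^{-1/2}$ has to be replaced by $n^{1-1/\alpha}$.

\begin{theorem}[Invertibility at and below the critical moment]\label{t:weak}
Let $\xi$ be non-constant, and suppose that $\E|\xi|^\alpha<\infty$ for some
$\alpha\in(0,2/3]$. Then for every $\delta\in(0,1)$ and all large $n$,
$$
  \P\big(s_n(A)\le n^{1-1/\alpha-\delta}\big)\le n^{-\delta/5}.
$$
\end{theorem}

\begin{theorem}[Optimality]\label{t:example}
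For every $\alpha\in(0,2/3)$ there is a non-constant $\xi$ with
$\E|\xi|^\alpha<\infty$ such that for every $\delta>0$,
$$
  \limsup_{n\to\infty}\ \P\big(s_n(A)\le n^{1-1/\alpha+\delta}\big)\ge\frac1{16}.
$$
In particular, \eqref{RV} fails for this $\xi$, whatever the constants.
\end{theorem}

\noindent{\bf Remarks.}
1. No centering, symmetry, density or regularity of the tail is assumed in
Theorems \ref{t:main} and \ref{t:weak}. The law in Theorem \ref{t:example} does
not depend on $n$.

2. Together with the Gaussian case, these theorems give the best exponent in the
lower bound on $s_n(A)$ that follows from a finite moment of order $\alpha$.
It equals $\min(-\frac12,\,1-\frac1\alpha)$ for every $\alpha>0$.

3. We do not decide whether \eqref{RV} itself holds at the endpoint
$\alpha=2/3$, where Theorem \ref{t:weak} gives $s_n(A)\ge n^{-1/2-o(1)}$.
We make no attempt to optimize $C$ and $c$.

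\subsection{The random normal}

Let $B$ consist of the first $n-1$ rows of $A$, and let $v$ be a unit vector in
$\ker B$. The main step in \cite{RV} is to show that the multiples $\theta v$
keep away from the non-zero integer points until $\theta$ is exponentially large.
The proof uses nets, which need a bound on the size of $B$, and it uses the fact
that $v$ is spread over many coordinates. With heavy tails both ingredients are
lost; for example, $v$ may be very close to a coordinate vector. We prove the
following substitute. Write
$$
  \Delta(x)=\dist(x,\Z^n),\qquad D_*=\exp(\log^4 n).
$$

\begin{theorem}[Random normal]\label{t:normal}
Let $\xi$ be non-constant with $\E|\xi|^\alpha<\infty$, where $\alpha>0$. There are
$c,\gamma>0$ such that the following holds for large $n$.
\begin{enumerate}
\item[(i)] With probability at least $1-e^{-cn}$, we have
$\Delta(\theta v)\ge c\sqrt n$ for all $\theta\in[D_*,e^{cn}]$.
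\item[(ii)] If $\alpha>2/3$, then with probability at least
$1-\exp(-c\log^{10}n)$, we have $\Delta(\theta v)\ge\log^3n$ for all
$\theta\in[n^{1/2-\gamma},D_*]$.
\end{enumerate}
\end{theorem}

\subsection{Outline of the argument}

The exponent $2/3$ has a simple origin. Suppose that $\xi$ takes a large value $L$
with probability about $\log n/n$, and is bounded otherwise. A moment of order
$\alpha$ allows $L\approx n^{1/\alpha}$. With constant probability, exactly one row
and one column contain no large entry. If they meet at a zero entry, then up to
permutations
$A=\left(\begin{smallmatrix}0&X^T\\ Y&A'\end{smallmatrix}\right)$, and
$$
  s_n(A)\le|X^TA'^{-1}Y|\approx\|A'^{-1}\|_{\HS}\approx n/L .
$$
This is below $n^{-1/2}$ when $L\gg n^{3/2}$. Thus the large entries can imitate
the deterministic shifts that are known to spoil invertibility under discrete
noise \cite{TV-smooth,JSS}. Section \ref{s:example} makes this precise.

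In Section \ref{s:soft} we reduce invertibility to an integral involving
$\Delta(\theta v)$. This is a version of the distance argument of \cite{RV} that
allows localized singular vectors. We compare the left and right singular vectors
scale by scale, and average over the coordinates of the more localized one. A row
can carry a large coordinate only if it is unusually light, and this is rare
enough to compensate for the shorter average. The reduction already gives
Theorem \ref{t:weak}.

Call $\theta$ a \emph{resonance} if $\Delta(\theta v)$ is small. In Section
\ref{s:high} we prove Theorem \ref{t:normal}(i). We show that the set of
resonances has polynomial doubling, and deduce that it has a long gap below $D_*$.
A volume computation, weighted by a determinant to compensate for the large
entries, extends the gap to exponential scales.

In Section \ref{s:moderate} we prove Theorem \ref{t:normal}(ii) and deduce Theorem
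\ref{t:main}. If $\theta v$ has a large coordinate, we use the randomness of the
corresponding column to turn a resonance into a much better integer approximation,
which can be ruled out by counting. Otherwise, we use the bounded entries in a
suitable set of rows, whose effect on $\theta v$ is almost linear. Both cases use
$\alpha>2/3$.

\section{Preliminaries}

We write $\|\cdot\|$ for the Euclidean and operator norms, and
$\ee(t)=e^{2\pi it}$. The notation $\Delta$ is used in every dimension, including
dimension one. A scalar added to a matrix stands for a multiple of the identity.
The rows of a matrix $W$ are $W_i$, and $W_I$ consists of the rows with indices in
$I$. The letter $G$ is an exception: it denotes an inverse or a pseudoinverse
$W^+$, and $G_i$ are its \emph{columns}. We abbreviate $\Span\{G_i:i\in S\}$ to
$\Span G_S$.

Until Section \ref{s:example}, $\xi$ is non-constant and $\E|\xi|^\alpha<\infty$.
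We may assume that $\alpha<1$ and that $n$ is large. Positive constants $C,c$ may
change from line to line and do not depend on $n$. Set
$$
  L=n^{1/\alpha},\qquad m=\lceil\log^{10}n\rceil .
$$
An event is \emph{very likely} if its probability is at least $1-e^{-cm}$.

\subsection{The bounded part of the matrix}

Let $\xi'$ be an independent copy of $\xi$. After rescaling,
$\P(1<|\xi-\xi'|<2)>0$. Choose $K$ and $p_1>0$ so that
$$
  \P(|\xi|>K)\le p_0,\qquad
  \P\big(|\xi|,|\xi'|\le K,\ 1\le|\xi-\xi'|\le2\big)\ge p_1 .
$$
Here $p_0=1/2$ if $\alpha\le2/3$; otherwise $p_0$ is a smaller constant, depending
only on $\alpha$, which is specified in Section \ref{s:moderate}. Our constants
depend on $\xi$ only through $\alpha,K,p_1$ and an upper bound on $\E|\xi|^\alpha$.
These can be chosen uniformly when a small independent uniform variable is added
to $\xi$. We may therefore assume that \emph{$\xi$ has a density}, so that all
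submatrices of $A$ have full rank, and pass to the limit at the end. (For Theorem
\ref{t:normal}, note that Corollary \ref{c:crude} shows in the limit that $B$ has
full rank with probability $1-e^{-cn}$. At such matrices $\pm v$ depends
continuously on $B$.)

Let $\mu=\E(\xi\mid|\xi|\le K)$, and let $\zeta$ be $\xi-\mu$ conditioned on
$|\xi|\le K$. Put
$$
  b_{ij}=\one_{\{|A_{ij}|\le K\}},\qquad N_{ij}=b_{ij}(A_{ij}-\mu),\qquad M=A-N .
$$
Conditionally on $(M,b)$, the $N_{ij}$ are independent, centered, bounded by $2K$,
and distributed as $b_{ij}\zeta$.

As in \cite{RT,Li}, we control large rows by weights with bounded geometric mean.
Let $\ell_i=1+\|M_i\|_1/L$. Then $\|A_i\|_1\le L\ell_i$. Since $t^\alpha$ is
subadditive, $\E\ell_i^\alpha\le C$. By Markov's inequality, for a suitable $C_1$,
\begin{equation}\label{H}
  \HH=\Big\{\prod_{i}\ell_i\le C_1^n\Big\}\quad\text{satisfies}\quad
  \P(\HH)\ge1-e^{-n}.
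\end{equation}

\subsection{Small ball estimates}

Let $\varphi_\xi(t)=\E\ee(t\xi)$, and define $\varphi_\zeta$ similarly. Let $Z$ be
$|\zeta-\zeta'|$ conditioned to lie in $[1,2]$, where $\zeta'$ is an independent
copy of $\zeta$. If $\varphi$ is $\varphi_\xi$ or $\varphi_\zeta$, then
$1-|\varphi(t)|^2\ge c\,\E\Delta(Zt)^2$, because $1-\cos2\pi t\ge8\Delta(t)^2$. Hence
\begin{gather}
  \prod_j|\varphi(x_j)|\le\exp\big(-c\,\E\Delta(Zx)^2\big)
  \le\E\exp\big(-c\Delta(Zx)^2\big),\label{char}\\
  |\varphi(t)|\le e^{-ct^2}\qquad\text{for }|t|\le1/4.\label{char0}
\end{gather}
We shall use the kernel
$\psi(u)=\big(\frac{\sin\pi u}{\pi u}\big)^2+\big(\frac{\cos\pi u}{\pi(u+1/2)}\big)^2$.
It satisfies
\begin{equation}\label{psi}
  \frac{c}{1+u^2}\le\psi(u)\le\frac{C}{1+u^2},\qquad
  \psi(u)=\int_{-1}^1\widehat\psi(\tau)\ee(\tau u)\,d\tau,\qquad|\widehat\psi|\le2 .
\end{equation}

For a positive semidefinite matrix $Q$ with eigenvalues $\lambda_j$, let
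$\tr_1Q=\sum_j\min(\lambda_j,1)$. By taking the span of the eigenvectors with
$\lambda_j\ge1$, we see that
\begin{equation}\label{tr1}
  \tr_1\Big(\sum_ix_ix_i^T\Big)<k\quad\Longrightarrow\quad
  \sum_i\dist(x_i,E)^2<k\ \text{ for a subspace $E$ with }\dim E<k .
\end{equation}

\begin{lemma}[Quadratic forms]\label{l:quad}
Let $Y$ have independent coordinates, with $|\E\ee(tY_i)|\le e^{-c_0t^2}$ for
$|t|\le c_0$. Then $\E\exp(-\ip{QY}{Y})\le\exp(-c\tr_1Q)$ for every $Q\succeq0$,
where $c>0$ depends only on $c_0$.
\end{lemma}

\begin{proof}
Truncating the eigenvalues, we may assume that $Q\preceq1$. For a standard Gaussian
vector $\bg$,
\begin{equation}\label{gauss}
  \exp(-\ip{QY}{Y})=\E_{\bg}\,\ee(\ip{Y}{w}),\qquad w=Q^{1/2}\bg/(\pi\sqrt2).
\end{equation}
Write the non-zero columns of $Q^{1/2}$ as $\sqrt{r_i}\,u_i$, with $\|u_i\|=1$ and
$r_i=Q_{ii}\le1$. Then $\sum r_iu_iu_i^T\preceq1$. The geometric Brascamp--Lieb
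inequality \cite{Ba} says that under this condition
$\E\prod f_i(\ip{\bg}{u_i})^{r_i}\le\prod(\E f_i(\bg_1))^{r_i}$ for all $f_i\ge0$.
Take $f_i(t)=|\E\ee(\sqrt{r_i}\,tY_i/\pi\sqrt2)|^{1/r_i}$. Then $f_i\le1$, and
$f_i(t)\le e^{-ct^2}$ for $|t|\le c_0$. So $\E f_i(\bg_1)\le e^{-c}$, and the lemma
follows.
\end{proof}

By \eqref{char0}, the lemma applies to the rows and columns of $A$, and to $Ax$ for
a fixed unit vector $x$.

\subsection{Lower bounds on the inverse}

The next lemma says that the columns of the inverse cannot be too small, even
modulo a subspace of low dimension.

\begin{lemma}[Columns of the inverse]\label{l:columns}
Let $W$ be an $n'\times n$ matrix, $n'\in\{n-1,n\}$, with independent rows and
almost surely of rank $n'$. Let $\beta\in(0,1/6)$ and $\sigma>0$ satisfy
$$
  \P\big(\|PW_i\|^2>\sigma^2\rank P\big)\le\beta
$$
for all $i$ and all orthogonal projections $P$. Let $1\le k\le\beta^2n$ and
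$G=W^+$. Then with probability at least $1-ne^{-k/3}$, for every subspace $E$ with
$\dim E\le k$, all but at most $6\beta n$ indices $i$ satisfy
$$
  \dist(G_i,E)\ge\frac{1}{4\sigma}\sqrt{\frac\beta k}.
$$
For $W=A$ or $W=B$, one can take $\beta=1/30$ and $\sigma=CL/\sqrt n$.
\end{lemma}

\begin{proof}
Split the rows into blocks of size $d=\lceil k/\beta\rceil$, discarding fewer than
$d\le2\beta n$ rows. For a block $I$, let $P$ project onto the orthogonal
complement of the rows outside $I$. Then $\rank P\le d+1$, and
$\ip{G_i}{PW_j}=\delta_{ij}$ for $i,j\in I$. By Chernoff's inequality, with
probability $1-e^{-k/3}$ all but $2\beta d$ indices $i\in I$ satisfy
$\|PW_i\|\le\sigma\sqrt{d+1}$.

Let $I'$ consist of those among these indices for which the conclusion fails.
Split each $G_i$ along $E\oplus E^\perp$. This writes the identity matrix of order
$|I'|$ as a matrix of rank at most $k$ plus a matrix of nuclear norm at most
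$|I'|\,\sigma\sqrt{d+1}\cdot\sqrt{\beta/k}/(4\sigma)\le|I'|/2$. Hence
$|I'|-k\le|I'|/2$, so $|I'|\le2\beta d$. Summing over the blocks gives the first
assertion.

For the second, a row of $A$ has no entry larger than $C'L$ in absolute value with
probability at least $59/60$, if $C'$ is large. The truncation
$\bar\xi=\xi\one_{\{|\xi|\le C'L\}}$ satisfies $\E\bar\xi^2\le CL^2/n$ and
$\E|\bar\xi|\le CL/n$. So the truncated row $\bar X$ has
$\E\|P\bar X\|^2\le C(L^2/n)\rank P$, and we apply Markov's inequality.
\end{proof}

\begin{lemma}[Tails of null vectors]\label{l:tails}
The following is very likely. For every $y$ with $|\supp(Ay)|\le m^2$ and every set
$S$ with $1\le|S|\le12n/m^2$,
$$
  \|y_{S^c}\|\ge\frac{n}{Lm^2\sqrt{|S|}}\,\|y_S\| .
$$
\end{lemma}

\begin{proof}
Fix $s=|S|$. Put $k=\lceil sm^{3/2}\rceil+m^3=o(n)$ and $\lambda=C_0kL/n$, with
$C_0$ large. By Lemma \ref{l:columns}, very likely the columns of $G=A^{-1}$ satisfy
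$\lambda^2\sum_i\dist(G_i,E)^2\ge4k$ whenever $\dim E\le4k$. By \eqref{tr1},
$\tr_1(\lambda^2GG^T)\ge4k$, and so $\tr\lambda^2(\lambda^2+AA^T)^{-1}\ge2k$.

Let $I$ be a set of $n-m^2$ rows. Let $V$ and $W$ be the submatrices of $A_I$ with
columns in $S$ and $S^c$, and put $R=\lambda^2(\lambda^2+WW^T)^{-1}$. Deleting a
column can only increase the trace above, and by interlacing, deleting a row
decreases it by at most one. Thus $\tr R\ge k$.

Condition on a matrix $W$ with $\tr R\ge k$. For a fixed unit $x\in\R^S$, Lemma
\ref{l:quad} gives $\|R^{1/2}Vx\|\ge c\sqrt k$ with probability $1-e^{-ck}$. Take a
union bound over $I$, $S$ and an $e^{-m}$-net of the unit sphere of $\R^S$. There
are at most $n^{m^2+s}e^{2ms}=e^{o(k)}$ choices. Since $\|A\|\le e^m$ is very likely,
we very likely have $\|R^{1/2}Vx\|\ge c\sqrt k\|x\|$ for all $I,S,x$. If $A_Iy=0$,
this gives
$$
  c\sqrt k\,\|y_S\|\le\|R^{1/2}Wy_{S^c}\|\le\lambda\|y_{S^c}\| .
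$$
It remains to use $k\le3sm^3$ and to take a union bound over $s$.
\end{proof}

\section{Invertibility: a soft argument}\label{s:soft}

In this section we reduce invertibility to a property of the random normal, and
prove Theorem \ref{t:weak}. Fix $\delta_0\in(0,1/10)$; constants may depend on it.

\subsection{Small ball probability for a light row}

For a unit vector $v$ and $\rho>0$, let
$$
  \II(v,\rho)=\rho\int_0^{2/\rho}e^{-c_*\Delta(\theta v)^2}\,d\theta\ \le\ 2,
$$
where $c_*>0$ is the constant produced by the next proof. The lemma is in the spirit
of the negative correlation inequalities of \cite{CJMS}.

\begin{lemma}[Joint small ball probability]\label{l:joint}
Let $X$ be a row of $A$, let $v$ be a fixed unit vector, and let
$0\preceq R\preceq1$ be fixed. Put $p(R)=\E e^{-\ip{RX}{X}}$. Then
$$
  \P\big(|\ip{X}{v}|\le\rho,\ \ip{RX}{X}\le8\big)\le C\,p(R)^{1-\delta_0}\,\II(v,\rho).
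$$
\end{lemma}

\begin{proof}
By \eqref{psi}, the probability is at most
$C\rho\int_{|\theta|\le1/\rho}|f(\theta)|\,d\theta$, where
$f(\theta)=\E\,\ee(\theta\ip{X}{v})e^{-\ip{RX}{X}}$. Clearly $|f|\le p(R)$. We also
have $f(\theta)=\E_{\bg}\prod_j\varphi_\xi(\theta v_j+w_j)$, with $w$ as in
\eqref{gauss} for $Q=R$. Use \eqref{char} with a small $c$, and the inequality
$\Delta(Z\theta v+Zw)^2\ge\frac12\Delta(Z\theta v)^2-4\|w\|^2$. This gives
$$
  |f(\theta)|\le\exp\big(\tr R-c\,\E\Delta(Z\theta v)^2\big)
  \le p(R)^{-C}\exp\big(-c\,\E\Delta(Z\theta v)^2\big),
$$
where the last step is Lemma \ref{l:quad}. A weighted geometric mean of the two
bounds and Jensen's inequality yield
$|f(\theta)|\le p(R)^{1-\delta_0}\,\E e^{-c_*\Delta(Z\theta v)^2}$. Now integrate,
using $Z\in[1,2]$.
\end{proof}

For $F\ge1$, define
$$
  |v|_F=\max\{\ip{x}{v}:\ \|x\|\le1,\ \|x\|_\infty\le1/F\}.
$$
A unit vector has $1/F\le|v|_F\le1$. The first bound below comes from Esseen's proof
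of the Kolmogorov--Rogozin inequality \cite{Es}.

\begin{lemma}[Low frequencies]\label{l:low}
Let $\|v\|=1$, $T>0$ and $\nu^2=\sum_j\min(v_j^2,T^{-2})$. Then
$$
  \int_0^Te^{-c_*\Delta(\theta v)^2}d\theta\le\frac C\nu,\qquad
  |v|_F\le\nu\Big(1+\frac TF\Big).
$$
\end{lemma}

\begin{proof}
Apply H\"older's inequality with the weights $w_j=\min(v_j^2,T^{-2})/\nu^2$, omitting
zero coordinates. It suffices to note that
$$
  \int_0^Te^{-c_*\Delta(\theta v_j)^2/w_j}\,d\theta
  \le C\big(|v_j|^{-1}+T\big)\sqrt{w_j}\le C/\nu .
$$
For the second bound, let $S=\{j:|v_j|>1/T\}$. Then $|S|\le T^2\nu^2$, so
$|v|_F\le\|v_{S^c}\|+\|v_S\|_1/F\le\nu+T\nu/F$.
\end{proof}

\subsection{Invertibility via the random normal}

From now on $v$ is again the random normal. Let $F$ range over the powers of two in
$[1,2\sqrt n)$, and put $\omega_F=(2\sqrt n/F)^{\delta_0}$.

\begin{proposition}[Reduction to the normal]\label{p:reduction}
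Let $0<t\le n^{-1/2}$, and let $r_F=C_2\omega_FFt$ for a large constant $C_2$.
Then for any numbers $\beta_F\ge0$,
$$
  \P(s_n(A)\le t)\le C\sum_F\Big(\omega_F^6\beta_F
  +n^2\,\E\big(\II(v,r_F|v|_F)-\beta_F\big)_+\Big).
$$
\end{proposition}

\begin{proof}
Suppose that $s=s_n(A)\le t$. Let $G=A^{-1}$, and let $u,u'$ be unit singular vectors
with $Au'=su$ and $A^Tu=su'$. Let $F_*$ be the largest value of $F$. For $F<F_*$, let
$u^F$ be the restriction of $u$ to the coordinates with $1/(2F)<|u_i|\le1/F$, and let
$u^{F_*}$ be the rest. In all cases $\|u^F\|_\infty\le1/F$ and
$|\supp u^F|\le4F^2$. Decompose $u'$ in the same way. Then
$$
  \frac1s=\ip{u'}{Gu}
  =\sum_F\Big\langle\sum_{F'\ge F}u'^{F'},Gu^F\Big\rangle
  +\sum_F\Big\langle\sum_{F'>F}u^{F'},G^Tu'^F\Big\rangle .
$$
Choose $c_F=c/\omega_F$ with $2\sum_Fc_F\le1$. One of the terms is at least $c_F/s$.
Since $A^T$ is distributed as $A$, we get $\P(s\le t)\le2\sum_F\P(\EE_F)$. Here
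$\EE_F$ is the event that $s\le t$ and $\ip{x}{Gu^F}\ge c_F/s$ for some $x$ with
$\|x\|\le1$ and $\|x\|_\infty\le1/F$.

Assume that $\EE_F$ occurs, and let $z=sG^Tx$. Then $\|z\|\le1$, while the sum of
$|z_i|$ over $\supp u^F$ is at least $c_FF$. The terms smaller than $c_F/(8F)$
contribute at most $c_FF/2$. By the Cauchy--Schwarz inequality, at least
$c_F^2F^2/4$ indices $i\in\supp u^F$ have $|z_i|\ge c_F/(8F)$. We record two
properties of each such $i$.

Let $B^{(i)}$ be $A$ without row $i$, and let $v^{(i)}$ be a unit vector in its
kernel. Since $G_i=v^{(i)}/\ip{A_i}{v^{(i)}}$ and $z_i=s\ip{x}{G_i}$,
\begin{equation}\label{close}
  |\ip{A_i}{v^{(i)}}|\le r_F\,|v^{(i)}|_F .
\end{equation}
Next, for $F<F_*$ let $R_i=(1+F^2B^{(i)T}B^{(i)})^{-1}$. The Schur complement formula
gives
\begin{equation}\label{schur}
  a_i:=\big((1+F^2AA^T)^{-1}\big)_{ii}=\frac1{1+F^2\ip{R_iA_i}{A_i}} .
\end{equation}
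As $Fs\le1$, we have $a_i\ge u_i^2/2\ge1/(8F^2)$. Therefore
\begin{equation}\label{light}
  \ip{R_iA_i}{A_i}\le8 .
\end{equation}
For $F=F_*$ we set $R_i=0$, so that \eqref{light} is trivial.

Apply Markov's inequality to the number of indices satisfying \eqref{close} and
\eqref{light}, and then Lemma \ref{l:joint} conditionally on $B=B^{(n)}$. We obtain
\begin{equation}\label{EF}
  \P(\EE_F)\le C\omega_F^2\,\frac n{F^2}\;\E\big[p(R_n)^{1-\delta_0}\,\II(v,r_F|v|_F)\big].
\end{equation}
For $F<F_*$ we have $e^{-\ip{R_nA_n}{A_n}}\le F^2a_n$ by \eqref{schur}, and
$\sum_ia_i=\tr(1+F^2A^TA)^{-1}\le\tr R_n$. Distinguish whether or not
$\sum_ia_i\le k$. Exchangeability of the rows and Lemma \ref{l:quad} give
$$
  \E\,p(R_n)\le F^2k/n+e^{-ck}\qquad\text{for every }k>0 .
$$
With $k=C\log(4n/F^2)$, Jensen's inequality yields
$\E\,p(R_n)^{1-\delta_0}\le C\omega_F^4F^2/n$. This is also true for $F=F_*$. To
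finish, insert $\II\le\beta_F+(\II-\beta_F)_+$ into \eqref{EF}, and use $p(R_n)\le1$
in the second term.
\end{proof}

\subsection{Proof of Theorem \ref{t:weak}}

Let $t=(n/L)n^{-\delta}\le n^{-1/2-\delta}$ and $\delta_0=\delta/100$. Fix $F$, and put
$\rho=r_F|v|_F$, $T=2/\rho$ and $w=T^2\nu^2$, with $\nu$ as in Lemma \ref{l:low}. That
lemma gives
$$
  \II(v,\rho)\le C/\sqrt w,\qquad\rho\le r_F\sqrt w\,(\rho/2+1/F).
$$
We claim that $w\ge n^{\delta/2}$ on the event of Lemma \ref{l:tails}. Suppose not.
Since $r_F\le Cn^{-\delta}$, the second inequality gives $\rho\le C\omega_Ft\sqrt w$.
The set $S=\{j:|v_j|>1/T\}$ has at most $w$ elements, and
$$
  \|v_{S^c}\|\le\nu=\rho\sqrt w/2\le C(n/L)\,n^{\delta_0-\delta/2}.
$$
In particular $\|v_S\|\ge1/2$. But then Lemma \ref{l:tails} gives
$\|v_{S^c}\|\ge(n/L)n^{-\delta/4}/(2m^2)$, a contradiction.

Proposition \ref{p:reduction} with $\beta_F=Cn^{-\delta/4}$ now bounds
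$\P(s_n(A)\le t)$ by $Cn^{3\delta_0-\delta/4}+n^3e^{-cm}\le n^{-\delta/5}$. \qed

\section{The random normal at high frequencies}\label{s:high}

Here we prove Theorem \ref{t:normal}(i). Any $\alpha>0$ is allowed in this section.

\subsection{Invertibility on integer vectors}

For $q\in\Z^n$, consider the level sets
$$
  T_1(q)=\{\theta\in\R/\Z:\Delta(\theta q)\le m\},\qquad
  T_2(q)=\{\theta\in\R/\Z:\Delta(\theta q)\le\sqrt n/m\},
$$
and write $|T_1|$, $|T_2|$ for their measures. Call $x=q+x'$ \emph{admissible} if
$q\in\Z^n$ and $x'\in L^{-2}\Z^n$ have disjoint supports, $|\supp x'|\le m^4$, and
$\|x\|_\infty\le e^m$. The next lemma is a counting statement of the kind developed in
\cite{FJLS}. Its proof combines the sumset argument of Hal\'asz \cite{Ha} with a
comparison to lazy random vectors, as in \cite{KKS}.

\begin{lemma}[Integer vectors]\label{l:integer}
With probability at least $1-e^{-cn}$, the following holds for all admissible
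$x=q+x'$ and all sets $I$ of at least $n-m^2$ rows. Let
$\Pi=\prod_{i\in I}(1+|\ip{A_i}{x}|)$.
\begin{enumerate}
\item[(a)] $\Pi^{1/n}\ge c|T_2(q)|/(m|T_1(q)|)$.
\item[(b)] If $|\supp q|>12n/m^2$, then $\Pi^{1/n}\ge c\sqrt n/m^3$.
\item[(c)] If $|\supp q|\le12n/m^2$ and $\|x\|\ge1/2$, then $|\ip{A_i}{x}|\ge c$ for at
least $cn$ indices $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{count}
  \sum_{\|q\|_\infty\le e^m}|T_2(q)|^n\le C^n .
\end{equation}
Let $W$ be an $n\times n$ matrix with independent entries, equal to $1$ and to $-1$ with
probability $p/2$ each and to zero otherwise, where $p=m^2/n$. Then
$$
  \P(\ip{W_i}{q}=0)=\int_0^1\prod_j(1-p+p\cos2\pi\theta q_j)\,d\theta\ge c|T_2(q)| .
$$
So the sum in \eqref{count} is at most $C^n$ times the expected number of such $q$ in
$\ker W$. That number is at most $(3e^m)^{\dim\ker W}$. A subspace of codimension at
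least $k$ contains $W_i$ with probability at most $(1-p)^k$, since on it $k$ coordinates
are determined by the others. If $\dim\ker W=k$, some $k$ rows lie in the span of the
rest. The expectation is therefore at most
$\sum_k\binom nk(3e^m)^ke^{-pk^2}\le(2e)^n$. This proves \eqref{count}.

(a) We have $|T_1|\ge e^{-2m}$. Condition on the coordinates outside $\supp q$. By
\eqref{psi} and \eqref{char}, $\ip{A_i}{x}$ falls in any given unit interval with
probability at most $C\int_0^1e^{-c\Delta(\theta q)^2}d\theta\le C|T_1|$. Summing over
unit intervals up to $e^{2m}$ gives $\E(1+|\ip{A_i}{x}|)^{-1}\le Cm|T_1|$. Hence
$\E\Pi^{-1}\le(Cm|T_1|)^n$, because the missing rows cost at most $e^{2m^3}$. By Markov's
inequality, (a) fails for given $x,I$ with probability at most $(Cc|T_2|)^n$. There are
$e^{o(n)}$ choices of $x'$ and $I$, so \eqref{count} proves (a) for small $c$.

(b) The mean of $\Delta(\theta q)^2$ over the circle is $|\supp q|/12>n/m^2$, so
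$|T_2|<1$. The sum of $j=\lfloor\sqrt n/m^2\rfloor$ copies of $T_1$ lies in $T_2$.
Non-empty compact subsets of the circle satisfy $|X+Y|\ge\min(1,|X|+|Y|)$ \cite{Kn}. Thus
$|T_2|\ge j|T_1|$, and (b) follows from (a).

(c) Lemma \ref{l:quad} in dimension one gives $\P(|\ip{A_i}{x}|\ge c)\ge c$. So (c) fails
for a given $x$ with probability at most $e^{-cn}$. There are only $e^{O(n/m)}$ such
vectors.
\end{proof}

\subsection{A gap between resonances}

\begin{lemma}[Existence of a gap]\label{l:gap}
Suppose that $\HH$ and the event of Lemma \ref{l:integer} occur. Then there is an integer
$1\le j\le\log^{5/2}n$ such that $\Delta(\theta v)^2>m$ for all
$\theta\in[L^{4j},L^{4j+3}]$.
\end{lemma}

\begin{proof}
Let $T=\{\theta\in[-D_*,D_*]:\Delta(\theta v)\le3m\}$, and write $kT$ for the sum of $k$
copies of $T$. We first bound the measure of $5T$.

Let $q$ be an integer point nearest to $nD_*v$. Then $|\ip{B_i}{q}|\le L\ell_i$, so Lemma
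\ref{l:integer}(a) gives $|T_2(q)|\le CmL|T_1(q)|$. For $|\tau|\le5/n$, the numbers
$\Delta(\tau q)$ and $\Delta(\tau nD_*v)$ differ by at most $1$. Hence
$|5T|\le nD_*|T_2(q)|$. Also, two points of $T_1(q)$ in an arc of length $1/n$ differ by an
element of $T/(nD_*)$. Covering the circle by $n$ arcs, we get $|T_1(q)|\le|T|/D_*$.
Altogether,
$$
  |5T|\le CmnL|T|\le L^3|T| .
$$
Now use Ruzsa's covering argument. Take a maximal set $X\subset4T$ for which the translates
$x+T$, $x\in X$, are disjoint. It has at most $L^3$ elements, and $4T\subset X+2T$.

Suppose the lemma fails, and put $r=\lfloor\log^{5/2}n\rfloor$. Choose
$\theta_j\in[L^{4j},L^{4j+3}]$ with $\Delta(\theta_jv)^2\le m$ for $1\le j\le r$. The $2^r$
subset sums of these numbers are $1$-separated and lie in $T$. Let
$s=\lceil2\log_2L\rceil$. Starting from each subset sum $\theta^{(0)}$, write successively
$$
  2\theta^{(k-1)}=x_k+\theta^{(k)},\qquad x_k\in X,\quad\theta^{(k)}\in2T,\quad1\le k\le s .
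$$
Since $2^r>L^{3s}$, two subset sums produce the same sequence $(x_k)$. Their difference
$\theta\in[1,D_*]$ satisfies $2^k\theta\in4T$. Thus $\Delta(2^k\theta v)\le12m$ for
$0\le k\le s$.

It follows that all but $O(sm^2)\le m^4$ coordinates $l$ satisfy
$\Delta(2^k\theta v_l)<1/4$ for every $k\le s$. For such $l$ this distance doubles at each
step, so $\Delta(\theta v_l)\le L^{-2}$. Hence there is an admissible $x$ with
$\|x-\theta v\|_\infty\le L^{-2}$. It satisfies $\|x\|\ge1/2$ and
$|\ip{B_i}{x}|\le\ell_i/L$. On $\HH$ we have $\prod_i(1+\ell_i/L)\le C^n$, and only
$O(n/\log n)$ indices have $\ell_i\ge cL$. This contradicts (b) or (c) of Lemma
\ref{l:integer}, depending on the support of the integer part of $x$.
\end{proof}

\subsection{Extending the gap}

For a matrix $W$, put $\mathcal D(W)=\det(1+WW^T/n)^{1/2}$. We have
$M_IM_I^T\preceq2A_IA_I^T+2N_IN_I^T$, and the same with $A$ and $M$ interchanged. Also
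$\det(1+P+Q)\le\det(1+P)e^{\tr Q}$ for $P,Q\succeq0$. Since $\|N\|_{\HS}\le2Kn$,
\begin{equation}\label{DM}
  C^{-n}\mathcal D(M_I)\le\mathcal D(A_I)\le C^n\mathcal D(M_I)\qquad\text{for every }I.
\end{equation}

\begin{lemma}[Ratio of determinants]\label{l:det}
For every set $I$ of rows and every $\eta\ge e^{-m}$,
$$
  \E\big[\mathcal D(A_I)\det(\eta^2+A_IA_I^T)^{-1/2}\big]\le C^nn^{-|I|/2}.
$$
\end{lemma}

\begin{proof}
We have $\det(n+A_IA_I^T)=\sum_{J\subset I}n^{|J|}\det(A_{I\setminus J}A_{I\setminus J}^T)$.
Fix $J$ with $|J|=k$, and add its rows to $A_{I\setminus J}$ one at a time. Let
$d_k,\dots,d_1$ be their distances to the span of the preceding rows. Then
$$
  \det(\eta^2+A_IA_I^T)\ge\det(A_{I\setminus J}A_{I\setminus J}^T)\prod_{j=1}^k(\eta^2+d_j^2).
$$
The subspace defining $d_j$ has codimension at least $j$. By Lemma \ref{l:quad}, the
conditional expectation of $(\eta^2+d_j^2)^{-1/2}$ is at most $Cj^{-1/2}+e^{m-cj}$. The
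product of these bounds is at most $C^ke^{Cm^2}/\sqrt{k!}$. Since
$n^{k/2}/\sqrt{k!}\le e^{n/2}$, summing over $J$ completes the proof.
\end{proof}

The next lemma rests on the principle that only a tiny fraction of vectors are
arithmetically structured, as in \cite{RV,T-Ber,LTV}. We measure this fraction by volume,
with the weight $\mathcal D(B)$, instead of counting the points of a net.

\begin{lemma}[No resonance after a gap]\label{l:extend}
There are constants $a,C_3>0$ with the following property. Let $1\le D_0\le e^m$ and
$LD_0\le D\le e^n$. Let $\EE$ be the event that
$$
  \Delta(Dv)\le a\sqrt n\qquad\text{and}\qquad
  \Delta(\theta v)^2\ge C_3\log D\ \text{ for all }\theta\in[D_0,D/2].
$$
Then $\P(\EE\cap\HH)\le e^{-n}$.
\end{lemma}

\begin{proof}
In this proof $C,c$ do not depend on $a$, and row indices run over $[n-1]$. Put
$t=a\sqrt n$, $t_0=D/D_0\ge L$ and $\psi_t(u)=t^{-1}\psi(u/t)$. Let $\cS$ be the
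deterministic set of all $x$ such that
$$
  \|x\|\le2D,\qquad\Delta(x)\le3t,\qquad
  \Delta(\tau x)^2\ge\tfrac14C_3\log D\ \text{ for }\tau\in[1/t_0,2/t].
$$

\emph{Step 1: a lower bound for an integral over $\cS$.}
A centered Gaussian vector with covariance $a^2(1+B^TB/n)^{-1}$ lies in
$\mathcal K=\{z:\|z\|\le2t,\ \|Bz\|\le2t\sqrt n\}$ with probability at least $1/2$. Bounding its
density, we see that $\mathcal K$ has volume at least $a^n/\mathcal D(B)$. On $\EE$ we have
$Dv+\mathcal K\subset\cS$, and by \eqref{psi}, $\prod_i\psi_t(\ip{B_i}{x})\ge c^nt^{1-n}$ for
$x\in Dv+\mathcal K$. Using \eqref{DM}, we obtain
\begin{equation}\label{step1}
  \P(\EE\cap\HH)\le\frac{C^nn^{n/2}}{a}\int_{\cS}
  \E\Big[\one_\HH\,\mathcal D(M_{[n-1]})\prod_i\psi_t(\ip{B_i}{x})\Big]dx .
\end{equation}

\emph{Step 2: widening the kernel.}
Let $\chi$ be a Schwartz function with $0\le\widehat\chi\le1$ and $\widehat\chi=1$ on
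$[-1,1]$, and let $\chi_{t_0}(u)=t_0^{-1}\chi(u/t_0)$. Since $t\le t_0$, comparison with
Cauchy densities gives $|\psi_t*\chi_{t_0}|\le C\psi_{t_0}$. The Fourier transform of
$\psi_t-\psi_t*\chi_{t_0}$ is supported in $1/t_0\le|\tau|\le1/t$. Therefore
$$
  \E\big[\psi_t(\ip{B_i}{x})\mid M,b\big]\le C\,\E\big[\psi_{t_0}(\ip{B_i}{x})\mid M,b\big]+\epsilon_i,
$$
where
$$
  \epsilon_i=2\int_{1/t_0\le|\tau|\le1/t}\ \prod_j|\varphi_\zeta(\tau x_j)|^{b_{ij}}\,d\tau .
$$
As $\P(b_{ij}=1)\ge1/2$, the expectation of the last product is at most
$\exp(-c\,\E\Delta(Z\tau x)^2)$. For large $C_3$ it follows that $\E\epsilon_i\le D^{-2}$ for all
$x\in\cS$.

The rows are conditionally independent given $(M,b)$. Multiply these bounds over $i$ and
expand. Let $I$ be the set of rows where the first term is chosen, and $I^c=[n-1]\setminus I$.
On $\HH$, Fischer's inequality and \eqref{DM} give
$\mathcal D(M_{[n-1]})\le C^nL^{|I^c|}\mathcal D(B_I)$. Moreover, $\HH$ implies
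$\HH_I=\{\prod_{i\in I}\ell_i\le C_1^n\}$. After these replacements the factors $\epsilon_i$,
$i\in I^c$, are independent of each other and of all the other factors. So the expectation in
\eqref{step1} is at most
\begin{equation}\label{step2}
  C^n\sum_I(L/D^2)^{|I^c|}\,\E\big[\one_{\HH_I}\mathcal D(B_I)\Phi_I(x)\big],\qquad
  \Phi_I(x)=\prod_{i\in I}\psi_{t_0}(\ip{B_i}{x}).
\end{equation}

\emph{Step 3: the set $\cS$ is thin.}
If $\|x-x'\|_\infty\le1$, then $|\ip{B_i}{x-x'}|\le t_0\ell_i$. By \eqref{psi}, on $\HH_I$ we
get $\Phi_I(x)\le\Phi_I(x')\prod_{i\in I}C\ell_i^2\le C^n\Phi_I(x')$. In each unit cube centered
at an integer point, $\cS$ has volume at most $(Ca)^n$. Hence on $\HH_I$,
$$
  \int_{\cS}\Phi_I\le(Ca)^n\int_{\|x\|\le3D}\Phi_I
  \le(Ca)^n\int_{\R^n}e^{-\pi n\|x\|^2/D^2}\Phi_I(x)\,dx .
$$
In each factor use $\psi(u)\le C\sum_{j\ge0}4^{-j}\exp(-\pi u^2/4^j)$. For
$\Lambda=\operatorname{diag}(2^{j_i})_{i\in I}$ and $\eta=t_0\sqrt n/D\ge e^{-m}$, we have
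$$
  t_0^{-|I|}\int e^{-\pi n\|x\|^2/D^2-\pi\|\Lambda^{-1}B_Ix\|^2/t_0^2}\,dx
  =\Big(\frac D{\sqrt n}\Big)^{n-|I|}\frac{\det\Lambda}{\det(\eta^2\Lambda^2+B_IB_I^T)^{1/2}} .
$$
Replace $\Lambda^2$ by $1$ in the denominator and sum over $(j_i)$. Lemma \ref{l:det} then gives
$$
  \E\Big[\one_{\HH_I}\mathcal D(B_I)\int_{\cS}\Phi_I\Big]\le(Ca)^nD^{|I^c|+1}n^{-n/2}.
$$
Together with \eqref{step1}, \eqref{step2} and $L\le D$, this yields
$\P(\EE\cap\HH)\le D(Ca)^n/a$. For a small constant $a$ this is at most $e^{-n}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:normal}(i)}

With probability $1-e^{-cn}$, the hypotheses of Lemma \ref{l:gap} hold, and none of the events
$\EE$ of Lemma \ref{l:extend} occurs with $D_0\le D_*$ a power of $L$ and $D\le e^{n/2}$ an
integer. Let $[D_0,L^3D_0]\subset[1,D_*]$ be the gap given by Lemma \ref{l:gap}. Since
$C_3\log D_*\le m$, we get $\Delta(Dv)>a\sqrt n$ for all integers $D\in[LD_0,L^3D_0]$.

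We extend this inequality by induction. If it holds for all integers in $[LD_0,D-1]$, then
$\Delta(\theta v)\ge a\sqrt n/2$ for all real $\theta\in[LD_0,D/2]$. As long as
$C_3\log D\le a^2n/4$ and $D\le e^{n/2}$, the failure of $\EE$ for the pair $(LD_0,D)$ shows that
$\Delta(Dv)>a\sqrt n$. Finally, $\theta\mapsto\Delta(\theta v)$ is $1$-Lipschitz, so we can pass
from integers to all $\theta$. \qed

\begin{corollary}[A crude bound on the inverse]\label{c:crude}
For every $\rho>0$, the columns of $G=A^{-1}$ satisfy
$\P(\max_i\|G_i\|\ge1/\rho)\le CnD_*\rho+e^{-cn}$. In particular, $\max_i\|G_i\|\le e^{m/3}$ is
very likely.
\end{corollary}

\begin{proof}
We may assume that $\rho\ge e^{-c'n}$ with $c'$ small. On the event of Theorem
\ref{t:normal}(i) we have $\II(v,\rho)\le2D_*\rho$. Since $\|G_n\|^{-1}=|\ip{A_n}{v}|$, it remains to
apply Lemma \ref{l:joint} with $R=0$ and take a union bound.
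\end{proof}

\section{The random normal at moderate frequencies}\label{s:moderate}

In this section $2/3<\alpha<1$. Define $\gamma\in(0,1/20)$ and the other parameters by
$$
  L=n^{3/2-10\gamma},\qquad h=n^{-1/2+\gamma},\qquad j_*=\lceil1/\gamma\rceil,\qquad
  \kappa=\frac1{4j_*},\qquad p_0=\frac\kappa{40}.
$$
We detect closeness to the integer lattice with the function
$$
  \Psi(x)=\prod_j\frac{3+\cos2\pi x_j}4=\E\,\ee(\ip{\Xi}{x}),\qquad
  e^{-C\Delta(x)^2}\le\Psi(x)\le e^{-c\Delta(x)^2}.
$$
Here $\Xi$ has independent coordinates, equal to $1$ and to $-1$ with probability $1/8$ each, and to
zero otherwise. For any random vector $y$,
\begin{equation}\label{Psi}
  \P\big(\Delta(y)\le2\log^3n\big)\le e^{C\log^6n}\,\E\Psi(y).
\end{equation}

\subsection{Very close integer points}

\begin{lemma}[Separation from the lattice]\label{l:separation}
Very likely, every $y$ with $|\supp(Ay)|\le m^2$ and $h<\|y\|\le e^m/2$ satisfies $\Delta(y)>h$.
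\end{lemma}

\begin{proof}
Let $\widetilde A$ be the matrix with rows $A_i/\ell_i$. Its rows have $\ell_1$-norm at most $L$. Its
$j$-th column has $\ell_1$-norm at most $L\sum_i\min(|A_{ij}|/L,1)$. The last sum has bounded mean
and independent terms in $[0,1]$, so very likely it is at most $m$ for all $j$. Then
$\|\widetilde A\|\le\sqrt mL$ by Schur's test. Assume this, together with $\HH$ and the events of
Lemmas \ref{l:tails} and \ref{l:integer}.

Suppose that $\|y-q\|\le h$ with $q\in\Z^n$. Then $S=\supp q$ is not empty. If $|S|\le12n/m^2$, we
use $\|y_S\|\ge\sqrt{|S|}/2$ and Lemma \ref{l:tails} to get $h\ge\|y_{S^c}\|\ge n/(2Lm^2)$, which is
false. Otherwise let $I=\{i:\ip{A_i}{y}=0\}$. By the inequality of arithmetic and geometric means,
$$
  \prod_{i\in I}(1+|\ip{A_i}{q}|)^{1/n}
  \le C_1\Big(1+\frac{\|\widetilde A(q-y)\|}{\sqrt n}\Big)\le C\sqrt m\,n^{1/2-9\gamma}.
$$
This contradicts Lemma \ref{l:integer}(b).
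\end{proof}

Lemma \ref{l:separation} and Corollary \ref{c:crude} also hold for matrices of order $n-1$, with the
same parameters $m,h$ and the same proofs.

\subsection{The randomness of one column}

\begin{lemma}[One column]\label{l:one}
Let $W$ be a fixed invertible matrix of order $n-1$ that satisfies the conclusion of Lemma
\ref{l:separation}, and suppose that the columns of $G=W^{-1}$ have norm at most $e^{m/3}$. Let
$0<\vartheta\le e^{m/3}$. Assume that for every $S$ with $|S|\le m^2$, at least $n/2$ indices $i$ satisfy
$\vartheta\dist(G_i,\Span G_S)>h$. If the coordinates of $Y$ are independent copies of $\xi$, then
$$
  \E\Psi(\vartheta GY)\le e^{-m}.
$$
\end{lemma}

\begin{proof}
Suppose not. By \eqref{char},
$\E\Psi(\vartheta GY)\le\E\exp\big(-c\sum_i\Delta(Z\vartheta\ip{\Xi}{G_i})^2\big)$. So for some
$z\in[1,2]$, the vectors $a_i=z\vartheta G_i$ satisfy
$$
  \P\Big(\sum_i\Delta(\ip{\Xi}{a_i})^2\le Cm\Big)\ge e^{-m}/2 .
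$$
Choose greedily $\lfloor n/(4m^2)\rfloor$ disjoint blocks of $m^2$ indices, so that in each block every
$a_i$ is at distance more than $h$ from the span of its predecessors. On the last event, some block
contributes at most $Cm^3/n$ to the sum. By the pigeonhole principle and the Cauchy--Schwarz
inequality, there is one block $I$ for which
$$
  \Omega=\Big\{\Xi:\ \sum_{i\in I}\Delta(\ip{\Xi}{a_i})\le Cm^{5/2}/\sqrt n\Big\}
$$
has probability at least $e^{-2m}$.

Write $a(\sigma)=\sum_{i\in I}\sigma_ia_i$, and choose $r$ with $2^r\le\sqrt n/m^3<2^{r+1}$. If
$\Xi^{(0)},\dots,\Xi^{(r)}\in\Omega$ and $\sigma\in\{0,1\}^I$, then
$\sum_j2^j\ip{\Xi^{(j)}}{a(\sigma)}$ is within $1/6$ of an integer. Let $\sigma,\sigma'$ be independent and
uniform in $\{0,1\}^I$, and let $\Xi^{(j)}$ be independent copies of $\Xi$. Then
$$
  \E\prod_{j=0}^r\Psi\big(2^ja(\sigma-\sigma')\big)
  =\E_\Xi\Big|\E_\sigma\,\ee\Big(\sum_{j=0}^r2^j\ip{\Xi^{(j)}}{a(\sigma)}\Big)\Big|^2
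  \ge\tfrac14e^{-2m(r+1)}\ge2e^{-3rm}.
$$
So for some fixed $\sigma'$, at least $2^{m^2}e^{-3rm}$ choices of $\sigma$ satisfy
$$
  \sum_{j=0}^r\Delta\big(2^ja(\sigma-\sigma')\big)^2\le Crm .
$$
For such $\sigma$, in all but $Crm$ coordinates the distance to $\Z$ stays below $1/4$ for all $j\le r$,
and hence doubles at each step. Thus, modulo the integer lattice, $a(\sigma-\sigma')$ is within
$2^{-r}\sqrt{Crm}+n^{-1/2}$ of a vector with at most $Crm$ non-zero coordinates, all in
$n^{-1}\Z\cap[0,1]$. There are at most $n^{Crm}$ such vectors. Since $r\log n=o(m)$, two different choices
$\sigma_1,\sigma_2$ give the same one. Then $y=a(\sigma_1-\sigma_2)$ satisfies
$$
  \Delta(y)\le m^4/\sqrt n\le h .
$$
But $Wy$ is supported in $I$, we have $\|y\|>h$ by the choice of the blocks, and
$\|y\|\le2m^2e^{2m/3}\le e^m/2$. This contradicts the assumption on $W$.
\end{proof}

\subsection{The randomness of many columns}

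From now on $G=B^+$. For $S\subset[n-1]$, put
$$
  g_i(S)=\dist(G_i,\Span G_S).
$$
We need a standard fact: if finitely many vectors lie within distance $d$ of a subspace $E$ of dimension
at most $k$, then they lie within $(k+1)d$ of the span of at most $k$ of them. To see it, project the
vectors onto $E$ and choose among the projections a basis of their span with maximal volume. By Cramer's
rule, every projection has coefficients in $[-1,1]$ in this basis.

\begin{lemma}[Many columns]\label{l:many}
Fix an integer $1\le k\le m^{j_*+2}$, a set $S_0\subset[n-1]$ with $|S_0|\le k$, and numbers $g,\Theta$ such that
\begin{equation}\label{gTheta}
  g\ge n^{-1+9\gamma},\qquad\Theta\ge n^{1/2-\gamma},\qquad\Theta g\le4n^\gamma .
\end{equation}
Let $\EE$ be the event that both of the following hold.
\begin{enumerate}
\item[(a)] For every $S\supset S_0$ with $|S|\le mk$, at least $\kappa n$ indices $i$ satisfy $g_i(S_0)\le g$ and
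$g_i(S)\ge n^{-\gamma}g/2$.
\item[(b)] Some $y\in\ker B$ satisfies $\Theta/2\le\|y\|\le\Theta$, $\ g\|y\|_\infty\le2h$ and $\Delta(y)\le\log^3n$.
\end{enumerate}
Then $\P(\EE)\le e^{-cmk}$.
\end{lemma}

\begin{proof}
Let $u=\lceil n^{4\gamma}/(\Theta g)^2\rceil$. By \eqref{gTheta},
\begin{equation}\label{u}
  cn^{2\gamma}\le u=o(n),\qquad ug\le2n^{-3\gamma},\qquad
  n^{2\gamma}\le\Theta g\sqrt u\le2n^{2\gamma},\qquad g\le4n^{-1/2+2\gamma},\qquad\Theta\le n .
\end{equation}
Since $mk$ is bounded by a power of $\log n$, we may discard events of probability $\exp(-n^c)$.

\emph{Step 1: a sample of the rows.}
Let $U$ be a uniformly random $u$-element subset of $[n-1]\setminus S_0$. Suppose that (a) holds. By Hoeffding's
inequality and a union bound over $S$, with probability at least $1/2$ the set $U$ contains at least
$\kappa u/2$ of the indices described in (a), for every $S$. At the cost of a factor of $2$, we may therefore fix
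$U$ and add this property to $\EE$.

For $V\subset U$, let $P_V$ be the projection onto the orthogonal complement $H_V$ of the rows $B_i$,
$i\notin S_0\cup V$. The space $H_U$ has dimension at most $2u$ and is independent of the rows in $U$. By
Hoeffding's inequality and the usual net bound for the operator norm, we may add two more properties to $\EE$:
\begin{equation}\label{noise}
  \|N_UP_U\|\le\lambda:=C\sqrt u,\qquad
  \sum_{i\in U}(1-b_{il})\le\kappa u/20\ \text{ for every column }l .
\end{equation}

\emph{Step 2: revealing the sensitive rows.}
Reveal $M$, $b$ and all rows outside $U$. For $V\subset U$, put
$$
  \Gamma(V)=(\lambda^2+M_VP_VM_V^T)^{-1}.
$$
Start with $V=U$. While some $i\in V$ has $\Gamma(V)_{ii}>2g^2$, remove the smallest such $i$ from $V$ and reveal
$N_i$. Each decision uses only revealed information. So, conditionally on the information $\mathcal F$ available at
the end, the rows $N_i$ with $i$ in the final set $V$ still have their original product law.

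Put $B'=B_VP_V$, $M'=M_VP_V$ and $N'=N_VP_V$. The kernel of $B'$ in $H_V$ is spanned by $v$ and the $G_i$, $i\in S_0$.
Hence the columns of $B'^+$ are the projections of $G_i$, $i\in V$, onto $(\Span G_{S_0})^\perp$, and their Gram
matrix is $(B'B'^T)^{-1}$. The same is true at every stage of the process. On $\EE$ we have $\|N'\|\le\lambda$, so
$\Gamma(V)\preceq2(B'B'^T)^{-1}$ and $\Gamma(V)_{ii}\le2g_i(S_0)^2$. Consequently, on $\EE$ no index with $g_i(S_0)\le g$ is
ever removed. In particular we may assume that $V$ is not empty.

At the end, $\lambda^2\tr\Gamma(V)\le C(ug)^2=o(1)$. Hence $M'M'^T\succeq4\lambda^2$, and the columns of the
$\mathcal F$-measurable matrix $G'=M'^+$ satisfy
\begin{equation}\label{upper}
  \|G'_i\|\le2g,\qquad i\in V .
\end{equation}
On $\EE$ we also have $B'B'^T\succeq\frac14M'M'^T$, that is, $G'^TG'\succeq\frac14(B'B'^T)^{-1}$. This implies
$\dist(G'_i,\Span G'_S)\ge\frac12g_i(S_0\cup S)$. With $k'=mk/2$, we conclude that
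\begin{equation}\label{lower}
  \begin{gathered}
  \text{for every $S\subset V$ with $|S|\le k'$, at least $\kappa u/2$ indices $i\in V$}\\
  \text{satisfy }\dist(G'_i,\Span G'_S)\ge n^{-\gamma}g/4 .
  \end{gathered}
\end{equation}
Property \eqref{lower} and the second property in \eqref{noise} are $\mathcal F$-measurable. From now on we condition on
$\mathcal F$ and assume both.

\emph{Step 3: linearization.}
Let $H'=H_V\cap\ker M'$, a space of dimension at most $k+1$, and let $J=G'N'$. Apply Hoeffding's inequality to the
coordinates of $Jz$, with $z$ in an orthonormal basis of $H'$. By \eqref{upper}, outside an event of probability
$\exp(-n^c)$,
$$
  \|Jz\|\le n^{\gamma/2}g\sqrt u\,\|z\|\qquad\text{for all }z\in H' .
$$
Assume this and $\EE$. Then $\|J\|\le2g\sqrt u\,\lambda\le Cn^{-3\gamma}$. Take $y$ from (b). Since $(M'+N')y=0$, the vector
$y_0=(1+J)y$ lies in $H'$. Therefore $\|Jy_0\|\le Cn^{5\gamma/2}$, and
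$$
  \|y-(y_0-Jy_0)\|=\|(1+J)^{-1}J^2y_0\|\le Cn^{-\gamma/2}.
$$
By \eqref{u} and $\gamma<1/20$, the vector $y_0$ belongs to
$$
  \{z\in H':\ \Theta/3\le\|z\|\le2\Theta,\ \ g\|z\|_\infty\le n^{-1/4}\}.
$$
This set contains a $1$-net of itself with at most $n^{Ck}$ points. Some point $z$ of the net satisfies
$\Delta(z-G'N_Vz)\le2\log^3n$. By \eqref{Psi}, it remains to prove that for each fixed $z$ in the net,
\begin{equation}\label{goal}
  \E\Psi(z-G'N_Vz)\le e^{-ck'} .
\end{equation}

\emph{Step 4: the linear problem.}
The left side of \eqref{goal} is at most
$$
  \E_\Xi\prod_{i\in V}\prod_l\big|\varphi_\zeta(z_l\ip{\Xi}{G'_i})\big|^{b_{il}} .
$$
By \eqref{upper}, with probability $1-ne^{-c\sqrt n}$ we have $|\ip{\Xi}{G'_i}|\le n^{1/4}g/4$ for all $i$. Then all
arguments of $\varphi_\zeta$ lie in $[-\frac14,\frac14]$. Let $V'$ be the set of $i\in V$ with
$\sum_lb_{il}z_l^2\ge\|z\|^2/2$. By \eqref{noise}, $|V\setminus V'|\le\kappa u/10$. By \eqref{char0}, the product is at most
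$$
  \exp(-c\ip{Q\Xi}{\Xi}),\qquad\text{where }Q=\Theta^2\sum_{i\in V'}G'_iG_i'^T .
$$
We claim that $\tr_1Q\ge k'$. If not, then by \eqref{tr1} all but $\kappa u/10$ of the vectors $G'_i$, $i\in V'$, lie within
$C\sqrt{k'/u}/\Theta\le C\sqrt{k'}\,n^{-2\gamma}g$ of a subspace of dimension less than $k'$. They then lie within
$Ck'^{3/2}n^{-2\gamma}g$ of the span of at most $k'$ of them. This contradicts \eqref{lower}. Lemma \ref{l:quad} now gives
\eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{t:normal}(ii)}

For $0\le j\le j_*$, let $\bar g_j$ be the largest number with the following property: for every $S$ with
$|S|\le m^{j+2}$, at least $(\frac12+j\kappa)n$ indices $i$ satisfy $g_i(S)\ge\bar g_j$. These numbers are
non-increasing in $j$. By Lemma \ref{l:columns}, very likely $\bar g_{j_*}\ge n^{-1+9\gamma}$, and we assume this.

Suppose that $y=\theta v$ satisfies $\Delta(y)\le\log^3n$ for some $\theta\in[n^{1/2-\gamma},D_*]$.

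\emph{Case 1: $\bar g_0\|y\|_\infty>h$.}
Choose $l$ with $|y_l|=\|y\|_\infty$. Let $Y$ be column $l$ of $B$, and let $W$ consist of the other columns. The
remaining coordinates of $y$ form the vector $-y_lW^{-1}Y$, so $\|W^{-1}Y\|\le\sqrt n$. Round $|y_l|$ up to
$\vartheta\in n^{-1}\Z$. Then
\begin{equation}\label{case1}
  \Delta(\vartheta W^{-1}Y)\le2\log^3n .
\end{equation}
The columns of $B^+$ are obtained from those of $W^{-1}$ by inserting a zero coordinate and projecting onto $v^\perp$.
Projection does not increase distances, so $(W,\vartheta)$ satisfies the distance hypothesis of Lemma \ref{l:one}.
The other hypotheses on $W$ very likely hold for all $l$. All these hypotheses concern only $W$ and $\vartheta$, and
$Y$ is independent of $W$. By Lemma \ref{l:one}, \eqref{Psi} and a union bound over $l$ and $\vartheta$, they hold
together with \eqref{case1} with probability at most $2n^2D_*e^{C\log^6n-m}\le e^{-m/2}$.

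\emph{Case 2: $\bar g_0\|y\|_\infty\le h$.}
Now $\theta\bar g_0\le\sqrt n\,h=n^\gamma$, so $\bar g_0/\bar g_{j_*}\le n$. Hence there is $j<j_*$ with
$\bar g_{j+1}\ge n^{-\gamma}\bar g_j$. Put $k=m^{j+2}$. By the maximality of $\bar g_j$, there is a set $S_0$ with
$|S_0|\le k$ such that fewer than $(\frac12+j\kappa)n$ indices have $g_i(S_0)>\bar g_j$. Take powers of two
$g\in[\bar g_j,2\bar g_j)$ and $\Theta\in[\theta,2\theta)$. Then \eqref{gTheta} holds, and the event of Lemma
\ref{l:many} occurs; property (a) follows from the definition of $\bar g_{j+1}$. For each $j$ there are at most
$n^{2k}$ choices of $(S_0,g,\Theta)$. So this case has probability at most $e^{-m}$. \qed

\subsection{Proof of Theorem \ref{t:main}}

By adjusting the constants, we may assume that $n$ is large and $e^{-c_1n}\le\e\le1$, with $c_1$ small. Apply
Proposition \ref{p:reduction} with $t=\e n^{-1/2}$ and $\delta_0=\gamma/4$. Let $T=n^{1/2-\gamma}$ and
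$\rho=r_F|v|_F\in[t,r_F]$. By Lemma \ref{l:low}, the frequencies $\theta\le T$ contribute to $\II(v,\rho)$ at most
$$
  \beta_F:=Cr_F(1+T/F)=C'\omega_F\,t\,(F+T).
$$
Let $\mathcal G$ be the event in Theorem \ref{t:normal}(i). By the two parts of that theorem, if $c_1$ is small enough,
$$
  \E\,\one_{\mathcal G}\int_T^{2/t}e^{-c_*\Delta(\theta v)^2}d\theta
  \le D_*\big(e^{-cm}+e^{-c_*\log^6n}\big)+\frac2t\,e^{-cn}\le n^{-2}.
$$
Hence $\E(\II(v,\rho)-\beta_F)_+\le r_Fn^{-2}+2e^{-cn}$, and
$$
  \P(s_n(A)\le t)\le Ct\sum_F\omega_F^7(F+T)+e^{-cn}.
$$
The sums are geometric: $\sum_F\omega_F^7F\le C\sqrt n$ and $T\sum_F\omega_F^7\le CTn^{7\gamma/8}\le C\sqrt n$. The right side
is therefore at most $C\e+e^{-cn}$. \qed

\section{Optimality of the moment assumption}\label{s:example}

\subsection{The inverse of a sparse matrix}

Let $W$ be an $n\times n$ matrix of independent Bernoulli variables with mean $p=\log n/n$. Let $\Omega$ be the event
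that $W$ has no zero row and no zero column. A theorem of Basak and Rudelson \cite[Theorem 1.1(i)]{BR}, for this value
of $p$, implies that for every fixed $\delta>0$,
\begin{equation}\label{BR}
  \P\big(\Omega\cap\{s_n(W)\le n^{-1-\delta}\}\big)\to0 .
\end{equation}
By Harris's inequality, $\P(\Omega)\ge(1-1/n)^{2n}\to e^{-2}$. We need the analogue of \eqref{BR} for the
Hilbert--Schmidt norm of the inverse.

\begin{lemma}[Hilbert--Schmidt norm]\label{l:HS}
For every $\delta\in(0,1/2)$ and all large $n$, with probability at least $1/8$ the matrix $W$ is invertible and
$\|W^{-1}\|_{\HS}\le n^{1+4\delta}$.
\end{lemma}

\begin{proof}
Obtain $\widetilde W$ by adding to the entries of $W$ independent variables uniform in $[-n^{-10},n^{-10}]$. Project row
$i$ of $\widetilde W$ onto the span of the other rows. Let $f_i$ be the norm of the vector of coefficients of this
projection, and let $d_i$ be the distance from the row to the span. Then $s_n(\widetilde W)\le d_i/\sqrt{1+f_i^2}$, so
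$$
  \|\widetilde W^{-1}\|_{\HS}^2=\sum_id_i^{-2}\le s_n(\widetilde W)^{-2}\sum_i(1+f_i^2)^{-1}.
$$
We shall prove that
\begin{equation}\label{f}
  \P(f_n\le R)\le C/n,\qquad\text{where }R=n^{1/2-\delta}.
\end{equation}
The last sum then has mean at most $C+n^{2\delta}$, so it is at most $n^{4\delta}$ with probability $1-o(1)$. When
$s_n(W)>n^{-1-\delta}$, the singular values of $W$ and $\widetilde W$ agree within a factor of $2$. Thus the lemma follows
from \eqref{BR} and $e^{-2}>1/8$.

To prove \eqref{f}, let $X$ be the last row of $\widetilde W$, and let $v$ be a unit normal to the other rows. Let
$\widehat W$ be $\widetilde W$ with its last row resampled. Put $G=(\widehat W^T)^{-1}$, and let $E_0$ be the line spanned by $Gv$.
Both are independent of $X$. Writing $X$ as a combination of the other rows and $v$, we see that $\dist(GX,E_0)\le f_n$.

Lemma \ref{l:columns} applies to $\widehat W^T$ with $\beta=n^{-\delta/2}$, $\sigma^2=2\log^2n/(\beta n)$ and $k=m$. So with
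probability at least $1-n^{-2}$, every subspace of dimension at most $m$ is within distance $3R$ of at most $6\beta n$ columns
of $G$. Condition on such a $\widehat W$, and on the uniform part of $X$.

Generate the Bernoulli part of $X$ in two rounds. First include each index in a set $J$ with probability $2p$, and then take a
uniformly random subset of $J$. With probability at least $1-n^{-2}$ we have $|J|<m$. Given $|J|<m$, reveal the elements of $J$ in
random order. Call $j$ bad if $G_j$ is within $3R$ of the span of $E_0$ and the previously revealed columns. Each element is bad
with conditional probability at most $7\beta$. So with probability at least $1-n^{-2}$, there are at most $10/\delta$ bad elements.

Consider two different subsets of $J$ that contain the same bad elements. By looking at the last element where they differ, we see
that they cannot both give $\dist(GX,E_0)\le R$. Hence
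$$
  \P(f_n\le R)\le2^{10/\delta}\,\E2^{-|J|}+3n^{-2}=2^{10/\delta}(1-p)^n+3n^{-2}\le C/n .\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{t:example}}

For an increasing sequence of integers $n_k$, put $p_k=\log n_k/n_k$ and $L_k=(n_k/\log^2n_k)^{1/\alpha}$. Choose the sequence to
grow so fast that
$$
  \sum_kp_k\le\frac14,\qquad\sum_k\frac1{\log n_k}<\infty,\qquad
  \sum_{j<k}n_j^2L_j\le\log n_k,\qquad n_k^2\sum_{j>k}p_j\to0 .
$$
Let $\xi_k$ be independent variables, where $\xi_k$ equals $L_k$ with probability $p_k$, equals $-n_k^2L_k$ with probability
$p_k/n_k^2$, and is zero otherwise. The negative value serves only to make $\xi_k$ centered. Let $\xi=\sum_k\xi_k$. Almost surely the
sum has finitely many non-zero terms. The variable $\xi$ is non-constant, and
$\E|\xi|^\alpha\le2\sum_kp_kL_k^\alpha<\infty$.

Write $n=n_k$, $p=p_k$, $L=L_k$, and consider the matrix of order $n+1$. Outside an event of probability $o(1)$, it equals
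$A=LW+N$. Here $W$ has independent Bernoulli entries with mean $p$, and $N$ is an independent matrix whose entries are copies of
$\sum_{j<k}\xi_j$. The entries of $N$ are centered and bounded by $\log n$, and they vanish with probability at least $1/2$.

Fix $\delta'\in(0,1/2)$ with $5\delta'<\min(\delta,\,1/\alpha-3/2)$. Let $\EE_{ij}$ be the event that row $i$ and column $j$ of $W$
vanish, and the complementary submatrix $W'$ is invertible with $\|W'^{-1}\|_{\HS}\le n^{1+4\delta'}$. These events are disjoint. By
Lemma \ref{l:HS}, their union has probability at least
$$
  (n+1)^2(1-p)^{2n+1}/8=1/8-o(1).
$$

Condition on a matrix $W$ in one of these events, say in $\EE_{11}$, and on the event $N_{11}=0$, which has probability at least $1/2$. Then
$$
  A=\begin{pmatrix}0&X^T\\Y&A'\end{pmatrix},\qquad A'=LW'+N',
$$
where $X$, $Y$ and $N'$ are independent parts of $N$. With probability $1-o(1)$ we have $\|N'\|\le C\sqrt n\log n$. By the choice of
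$\delta'$, this is $o(s_n(LW'))$. Hence $\|A'^{-1}\|_{\HS}\le2n^{1+4\delta'}/L$. Applying $A$ to the vector $(1,-A'^{-1}Y)$ gives
$s_{n+1}(A)\le|X^TA'^{-1}Y|$. Moreover,
$$
  \E_{X,Y}(X^TA'^{-1}Y)^2\le\|A'^{-1}\|_{\HS}^2\log^4n .
$$
By Chebyshev's inequality, $s_{n+1}(A)\le n^{1-1/\alpha+5\delta'}$ with conditional probability $1-o(1)$. The unconditional probability is
therefore at least $1/16-o(1)$. \qed

\end{document}
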